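\documentclass[aps,pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bS}{\mathbf S}
\newcommand{\bj}{\mathbf j}

\begin{document}

\title{Spin superdiffusion of lattice fermions in one dimension at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study long-time spin transport in the one-dimensional Hubbard model. For a balanced gas at any nonzero interaction, positive temperature and chemical potential, we prove that the Green--Kubo diffusion coefficient on the time scale $t$ satisfies $c\,t^{1/5}\le D(t)\le C\,t/\ln t$. The diffusion constant is therefore infinite and the Drude weight is zero. The dynamical exponent, if it exists, is at most $1+1/\sqrt3\approx1.58$; the conjectured value is $3/2$. The same bounds hold for charge at half filling. For an imbalanced gas we prove that the transverse spin diffusion coefficient stays bounded. Further, in a box of $L$ sites we show that the integrated relaxation time of a weak spin imbalance between the walls is at most of order $L^{3/2}$. The proofs use one Yangian generator and require neither the Bethe ansatz nor a hydrodynamic assumption.
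\end{abstract}

\maketitle

\section{I. Introduction}

Whether a conserved quantity obeys Fick's law is a basic question about any system of interacting fermions. Cold atoms allow it to be asked for a known Hamiltonian. Spin transport has been measured in trapped Fermi gases~\cite{sommer}, in Hubbard lattices~\cite{nichols} and in Heisenberg chains~\cite{wei}.

Snyder and De Silva~\cite{sds} studied this question for trapped lattice fermions in one dimension. Using the local density approximation (LDA), they assigned to each point of the cloud the spin diffusion coefficient of a homogeneous Hubbard chain. They estimated this coefficient at weak coupling from two short-time moments of the current correlation function, found it finite, and deduced a damping rate.

Integrability leads to a different picture at long times. In an imbalanced gas the longitudinal spin current generically overlaps with conserved charges and is ballistic~\cite{znp,idn}. In a balanced gas these overlaps vanish. There, generalized hydrodynamics and numerical work predict superdiffusion, with $D(t)\sim t^{1/3}$ and dynamical exponent $z=3/2$~\cite{idmp,fava,moca}. The same is predicted for charge at half filling, but this is disputed: Ref.~\cite{cs} argues for normal diffusion at all finite temperatures. Arguments for a vanishing Drude weight rest on the string description of Bethe states~\cite{idn,cnp}.

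Much less has been proved. The strongest result we know for the balanced Hubbard chain is due to Prosen~\cite{prosen}. From the Yangian generator of Uglov and Korepin~\cite{uk} he obtained a \emph{finite} lower bound on the diffusion constant at infinite temperature. The bound of Ref.~\cite{mkp} gives a divergence once Drude weights are supplied by generalized hydrodynamics~\cite{idmp}. Doyon~\cite{doyon} derived superdiffusive exponents from bilinear charges under assumptions on dynamical clustering. For the Heisenberg chain at infinite temperature, Takasan~\cite{takasan} has recently proved $z=3/2$ with transfer matrices of large auxiliary spin. He also reports proofs for Heisenberg and other rational spin chains in manuscripts~\cite{others} that we know only through his account. His proof relies on the XXZ Lax operator and the infinite-temperature state.

Here we prove that spin transport in the balanced Hubbard chain is faster than diffusive and slower than ballistic, at every positive temperature and every filling. We start from Prosen's operator and cut off its range, as was done for bilinear charges in Refs.~\cite{doyon,takasan}. In Ref.~\cite{takasan} the error caused by the cutoff is reduced by averaging with transfer matrices. We average over time instead and bound the error by the diffusion coefficient itself, which gives a closed inequality for $D(t)$. The upper bound follows from multiplying the same operator by the total spin.

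Section II defines the model and collects the estimates we need. Section III states and proves the results for the spin current, the diffusion coefficient and the damping rate. Section IV discusses their consequences and what remains open.

\section{II. Formalism}

We set the tunneling amplitude, the lattice constant and $\hbar$ to one, and use $t$ for time. With the spinor $c_x=(c_{x\uparrow},c_{x\downarrow})^T$, the Hamiltonian is
\begin{equation}
H=H_0-\mu N-hM,\qquad H_0=\sum_x(T_x+Ud_x),
\end{equation}
where $T_x=-(c_x^\dagger c_{x+1}+c_{x+1}^\dagger c_x)$, $d_x=n_{x\uparrow}n_{x\downarrow}$, $N=N_\uparrow+N_\downarrow$ and $M=N_\uparrow-N_\downarrow$. In the LDA each position in the trap corresponds to one value of $\mu$. The spin density and current are
\begin{equation}
S^a_x=\tfrac12c_x^\dagger\sigma^ac_x,\qquad
j^a_x=\tfrac i2\left(c_{x+1}^\dagger\sigma^ac_x-c_x^\dagger\sigma^ac_{x+1}\right),\qquad
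\dot S^a_x=j^a_{x-1}-j^a_x ,
\end{equation}
with $a=1,2,3$. Observables are even in the fermions and evolve as $A(t)=e^{iH_0t}Ae^{-iH_0t}$. For $h\neq0$ this is the frame rotating with the field. We write $A_x$ for the translate of $A=A_0$.

The bracket $\langle\cdot\rangle$ is the Gibbs state of $H$ at inverse temperature $\beta<\infty$, on the infinite chain unless stated otherwise. Positive constants $c,C$ may depend on $U,\beta,\mu,h$ and may change from line to line. We define
\begin{equation}
(A,B)=\langle A^\dagger B\rangle-\langle A^\dagger\rangle\langle B\rangle,\qquad
(A,B)_k=\sum_xe^{ikx}(A,B_x),\qquad \|A\|_0^2=(A,A)_0 .
\end{equation}
With $\chi=\|S^3\|_0^2$, the diffusion coefficient on the time scale $t$ is
\begin{equation}
D^a(t)=\frac1\chi\int_0^\infty du\,e^{-u/t}\,{\rm Re}\,(j^a,j^a(u))_0 .\label{GK}
\end{equation}
Its limit as $t\to\infty$ is the Green--Kubo diffusion constant. The limit of $D^a(t)/t$ is proportional to the Drude weight. At $h=0$ the three components agree and we write $D(t)$. Using the Kubo--Mori product would multiply the spectral measure of the current by $\tanh(\beta\omega/2)/(\beta\omega/2)=1+O(\omega^2)$, which changes $D^a(t)$ only by $O(1/t)$.

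\subsection{Clustering}

The Jordan--Wigner transformation turns $H$ into a translation-invariant nearest-neighbor spin chain. It maps even observables on an interval to observables on the same interval. We can therefore use three published results, which hold at every $\beta<\infty$, uniformly in the length of an open chain.

(i) The Gibbs states of open chains converge in the bulk to a unique state, and $\|e^{\beta H/2}T_xe^{-\beta H/2}\|_{\rm op}\le C$~\cite{araki}. It follows that $\langle T_xA^\dagger AT_x\rangle\le C\langle A^\dagger A\rangle$.

(ii) If the left part $X$ and the right part $Y$ of the chain are a distance $d$ apart, their reduced density matrices satisfy $\|\rho_{XY}(\rho_X\otimes\rho_Y)^{-1}-1\|_{\rm op}\le Ce^{-cd}$~\cite{bcp}. For $A$ supported in $X$ and $B$ in $Y$, the Cauchy--Schwarz inequality then gives
\begin{equation}
|(B,A)|\le Ce^{-cd}\,\|A\|_{\rm op}\,\langle B^\dagger B\rangle^{1/2}.\label{mix}
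\end{equation}

(iii) For local $A$, the operator $A(u)$ is within $C_Ae^{-c(r-v_{\rm LR}|u|)}$ of an observable supported in $[-r,r]$~\cite{lr}.

Let $A^1,\dots,A^n$, $2\le n\le6$, be components of $\bS$ or $\bj$ with their means subtracted. We define cumulants by the usual expansion of moments over partitions, keeping the order of the factors. There is a constant $v\ge1$ such that
\begin{equation}
|\langle A^1_{x_1}(u_1);\dots;A^n_{x_n}(u_n)\rangle|\le Ce^{-cd}
\quad\text{if}\quad d:=\max_{i,l}|x_i-x_l|\ge v\max_i|u_i| .\label{cum}
\end{equation}
Indeed, some gap between neighboring points is at least $d/5$. By (iii) we may truncate each factor to radius $d/12$. By (ii) all moments then factorize across the gap, so the cumulant vanishes up to the stated error.

Next let $W$ be a sum of products $A^1_0A^2_{x_2}\cdots A^p_{x_p}$ over $|x_i|\le R$, with $p=2$ or $3$ and coefficients of modulus at most one. Then
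\begin{equation}
\|W\|_0^2\le CR^{p-1}.\label{prod}
\end{equation}
To see this, expand $(W,W_x)$ in cumulants. A contributing partition has no singletons, so it has at most $p$ blocks, and one block links $W$ to $W_x$. The sums over relative positions inside each block converge by Eq.~(\ref{cum}). Each remaining block has $O(R)$ positions relative to the linking one.

\subsection{Dependence on momentum}

We will need to compare the dynamics at small momentum with the dynamics at zero momentum. The following lemma does this by the Wold decomposition of prediction theory.

\medskip\noindent\textbf{Lemma 1.} \emph{There are a Hilbert space $\cK$ and self-adjoint operators $\cL(k)$ on it, with $\|\cL(k)-\cL(k')\|\le C|k-k'|$, such that every local $A$ defines a smooth $\cK$-valued function $\hat A(k)$ and}
\begin{equation}
(A,B(u))_k=\big(\hat A(k),e^{iu\cL(k)}\hat B(k)\big)_{\cK}.\label{fibre}
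\end{equation}

\noindent\emph{Proof.} Let $\cH$ be the completion of the local observables, modulo constants, in the product $(\cdot,\cdot)$. Time evolution is a unitary group $e^{iu\cL}$ on $\cH$. Let $\cH_x$ be the closure of the observables supported in $[x,\infty)$, and let $E_x$ project onto it.

For local $A$ we have $E_xA=A$ when $x$ lies to the left of the support. By Eq.~(\ref{mix}), $E_xA$ decays exponentially as $x\to+\infty$. Hence $\cH$ is the orthogonal sum of the spaces $\cK_x=\cH_x\ominus\cH_{x+1}$. We identify them by translation with one space $\cK$ and set $\hat A(k)=\sum_xe^{-ikx}(E_x-E_{x+1})A$, which is smooth in $k$.

The map $G_xA=[T_{x-1},A]$ is bounded on $\cH$ by (i). The group $e^{iu(\cL-G_x)}$ is the evolution with the bond $(x-1,x)$ removed, so it preserves $\cH_x$. Put $\Gamma_x=(1-E_x)G_xE_x$. The bounded operator $G_x-\Gamma_x-\Gamma_x^\dagger$ also preserves $\cH_x$. By the Dyson series, so does the group generated by $\cL-\Gamma_x-\Gamma_x^\dagger$. This group is unitary and therefore commutes with $E_x$.

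Since $G_x$ maps $\cH_x$ into $\cH_{x-1}$ and annihilates $\cH_{x+1}$, the operator $\Gamma_x$ maps $\cK_x$ into $\cK_{x-1}$ and vanishes on every other $\cK_y$. Thus $\cL-\sum_y(\Gamma_y+\Gamma_y^\dagger)$ commutes with every $E_x$ and with translations. It acts as the same self-adjoint operator $\cL_*$ in each $\cK_x$. Fourier transformation gives $\cL(k)=\cL_*+e^{ik}\Gamma+e^{-ik}\Gamma^\dagger$ with $\Gamma$ bounded, and gives Eq.~(\ref{fibre}) for almost every $k$. Both sides are continuous in $k$, so it holds for all $k$. \hfill$\square$

\medskip
Let $R_t(k)=[1-it\cL(k)]^{-1}$, and let $\nu$ be the spectral measure of $\cL(0)$ in the vector $\hat j^3(0)$. Equation~(\ref{GK}) becomes
\begin{equation}
f(t):=\frac{\chi D^3(t)}t=\int\frac{\nu(d\omega)}{1+t^2\omega^2}=\|R_t(0)\hat j^3(0)\|^2 .\label{f}
\end{equation}
Note that $t^2f(t)$ is nondecreasing.

\section{III. The results}

In all three theorems $U\ne0$, $0<\beta<\infty$, and $\mu$ is arbitrary.

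\medskip\noindent\textbf{Theorem 1.} \emph{Let $h=0$. For all sufficiently large $t$,}
\begin{equation}
c\,t^{1/5}\le D(t)\le C\,\frac t{\ln t}.\label{main}
\end{equation}
\emph{Moreover,}
\begin{equation}
\limsup_{t\to\infty}\,D(t)/t^{\,2-\sqrt3}>0.\label{limsup}
\end{equation}
\emph{The same statements hold for the charge diffusion coefficient at $\mu=U/2$ and any $h$.}

\medskip\noindent\textbf{Theorem 2.} \emph{Let $h\ne0$. Then $D^1(t)=D^2(t)\le C$ for all $t\ge1$.}

\medskip
For the third result, take an open chain of $L$ sites at $h=0$. Let $\Phi=\sum_x\varphi(x/L)S^3_x$, where $\varphi$ is a fixed real Lipschitz function with $\varphi(0)\ne\varphi(1)$. Prepare the Gibbs state of $H-\epsilon\Phi$ and switch off $\epsilon$ at time zero. Let $\epsilon\beta\Delta(u)$ be the expectation of $S^3_1-S^3_L$ at time $u$, to first order in $\epsilon$.

\medskip\noindent\textbf{Theorem 3.} \emph{For large $L$, $|\Delta(0)|\ge c$ and}
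\begin{equation}
\tau_L:=\sup_{t>0}\left|\int_0^t\frac{\Delta(u)}{\Delta(0)}\,du\right|\le CL^{3/2}.\label{box}
\end{equation}

\subsection{The spin current}

\emph{The Yangian relation.} On an open chain with sites $1,\dots,L$, the total spin current is the local part of the operator~\cite{uk,prosen}
\begin{equation}
\mathbf Q=\sum_{x=1}^{L-1}\bj_x+U\sum_{x<y}\bS_x\times\bS_y,\qquad \dot{\mathbf Q}=2(\bS_1-\bS_L).\label{Y}
\end{equation}
We verify this known relation because we also need its local form. Let $\boldsymbol\Sigma=\bS_x+\bS_{x+1}$. We have $i[T_x,\bS_{x+1}]=-i[T_x,\bS_x]=\bj_x$, and $\bj_x$ is a vector under $\boldsymbol\Sigma$. Hence
\begin{equation}
i[T_x,(\bS_x\times\bS_{x+1})^a]=-\tfrac12\epsilon^{abc}\{j^b_x,\Sigma^c\}=\tfrac i2[\boldsymbol\Sigma^2,j^a_x]=-i[d_x+d_{x+1},j^a_x].\label{two}
\end{equation}
For the last step, note that $\boldsymbol\Sigma^2$ and $d_x+d_{x+1}$ are constant unless the two sites hold two particles. With two particles, $\bj_x$ connects only the triplet with the doubly occupied singlets. On both, $\boldsymbol\Sigma^2+2(d_x+d_{x+1})$ equals $2$.

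By Eq.~(\ref{two}), the adjacent pairs in $\mathbf Q$ cancel the commutator of the current with the interaction. The other commutators of $T_x$ with the double sum cancel in pairs, and $d_x$ commutes with all spins. What remains is the free-fermion commutator $i[\sum T_x,\sum\bj_y]=2(\bS_1-\bS_L)$. This proves Eq.~(\ref{Y}).

On the infinite chain, fix a smooth function $\gamma$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $\ell\ge1$ define
\begin{equation}
\mathbf q=\bj_0+U\sum_{r\ge1}\gamma(r/\ell)\,\bS_0\times\bS_r .
\end{equation}
The pairwise cancellation now fails only where $\gamma$ varies. Up to lattice gradients $B_1-B_0$ of local observables, which drop out of every sum over translates,
\begin{equation}
\dot{\mathbf q}=U\sum_{r\ge1}w_r\,\bj_0\times(\bS_{r+1}+\bS_{-r}),\qquad w_r=\gamma\Big(\frac r\ell\Big)-\gamma\Big(\frac{r+1}\ell\Big).\label{qdot}
\end{equation}
The weights vanish outside $[\ell,3\ell]$ and satisfy $\sum_rw_r=1$ and $|w_r|\le C/\ell$. Summation by parts shows that their Fourier transform obeys $|\hat w(k)|\le C(1+\ell|k|)^{-3}$ for $|k|\le\pi$. Subtracting the mean from the spins changes $\mathbf q$ only by a gradient, so Eq.~(\ref{prod}) gives
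\begin{equation}
\|q^a\|_0^2\le C\ell .\label{qnorm}
\end{equation}

\emph{Overlap with the current.} We must exclude an accidental zero of the overlap at some temperature or filling. Let $p_1>0$ be the Gibbs probability that an isolated site is singly occupied.

\medskip\noindent\textbf{Lemma 2.} \emph{For every $h$, $\chi>0$. For $h\neq0$, $\langle S^3\rangle\ne0$. For $h=0$,}
\begin{equation}
\kappa:=\lim_{\ell\to\infty}(j^3,q^3)_0=\lim_{L\to\infty}\langle S^3_1M\rangle_L\ge\tfrac12p_1e^{-2\beta},\label{kappa}
\end{equation}
\emph{where $\langle\cdot\rangle_L$ refers to the open chain.}

\medskip\noindent\emph{Proof.} Let $h=0$ and $X=\sum_xxS^3_x$, so that $\dot X=\sum_xj^3_x$. The two- and three-point functions in $\langle\dot XQ^3\rangle_L$ are cumulants. By Eq.~(\ref{cum}) and dominated convergence, the first limit in Eq.~(\ref{kappa}) exists and equals $\lim\langle\dot XQ^3\rangle_L/L$. Stationarity, Eq.~(\ref{Y}) and reflection symmetry give
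\[
\langle\dot XQ^3\rangle_L=-\langle X\dot Q^3\rangle_L=2\sum_x(L+1-2x)\langle S^3_xS^3_1\rangle_L=L\langle S^3_1M\rangle_L+O(1).
\]
This proves the equality.

For the remaining claims we use the loop representation of Aizenman and Lieb~\cite{al}, at general $h$. Order all $\uparrow$ operators before all $\downarrow$ operators. Every hop on the open chain then has matrix element $+1$ in $-H$. Expanding ${\rm Tr}\,e^{-\beta H}$ in the hopping gives a positive measure on occupation histories on the cylinder $[1,L]\times(\mathbb R/\beta\mathbb Z)$.

Draw a vertical line wherever a site is singly occupied, directed upward for $\uparrow$ and downward for $\downarrow$. The possible hops are
\[
(\sigma,0)\leftrightarrow(0,\sigma),\qquad(\sigma,2)\leftrightarrow(2,\sigma),\qquad(\sigma,-\sigma)\leftrightarrow(0,2)\text{ or }(2,0).
\]
At each hop exactly one line begins or ends on each of the two sites, and we join these two ends. The result is a family of disjoint, oriented, simple closed curves. Their winding numbers are $0$ or $\pm1$ and add up to $M$. Reversing one curve gives another allowed history with the same site charges. Given the unoriented history, the orientations are therefore independent, with weights $e^{\pm\beta h}$ for a winding curve. If $n_w$ is the number of winding curves,
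\[
\langle M\rangle_L=\tanh(\beta h)\langle n_w\rangle,\qquad {\rm Var}\,M\ge\langle n_w\rangle/\cosh^2(\beta h).
\]

Since $\|T_x\|_{\rm op}=2$, removing a bond multiplies the partition function by at least $e^{-2\beta}$. A given site is thus singly occupied and free of hops with probability at least $p_1e^{-4\beta}$, or $p_1e^{-2\beta}$ at the wall. Such a site is a winding curve. Hence $\langle n_w\rangle\ge Lp_1e^{-4\beta}$, which proves the first two claims.

At $h=0$, only the curve through site $1$ at time zero contributes to $2\langle S^3_1M\rangle_L$. It contributes its winding number when oriented upward at that point. If it winds, it divides the cylinder in two, and the part containing the left wall lies on its left. Its winding number is then $+1$. No contribution is negative, so $2\langle S^3_1M\rangle_L\ge p_1e^{-2\beta}$. \hfill$\square$

\subsection{The local spin diffusion coefficient}

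\emph{Lower bounds.} Let $h=0$, let $\ell$ be large, and put
\[
s=\ell/v,\qquad \bar q=\frac1s\int_0^sq^3(u)\,du .
\]
We claim that
\begin{equation}
|(j^3,\bar q)_0|\ge\kappa/2,\qquad\|\bar q\|_0^2\le C\ell,\qquad\|\dot{\bar q}\|_0^2\le Cf(\ell)/\ell .\label{three}
\end{equation}
By Eq.~(\ref{qdot}), $(j^3,\dot q^3(u))_0$ is a sum of third cumulants of diameter at least $\ell$. For $|u|\le s$ it is $O(e^{-c\ell})$ by Eq.~(\ref{cum}), and Lemma 2 gives the first claim. The second follows from Eq.~(\ref{qnorm}).

For the third claim it suffices to treat $V=\sum_rw_rj^1_0S^2_{r+1}$, since the other three terms of $\dot q^3$ are handled identically. Expand $(V,V_x(u))$ in cumulants for $|u|\le s$. The fourth cumulant has diameter at least $\ell$. In the pairing that joins each current to a spin, one of the two pairs has length at least $\ell$. Both contributions are $O(e^{-c\ell})$ after summation. The remaining pairing gives
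\begin{equation}
(V,V(u))_0=\int_{-\pi}^{\pi}\frac{dk}{2\pi}|\hat w(k)|^2\,(j^1,j^1(u))_k\,(S^2,S^2(u))_{-k}+O(e^{-c\ell}).
\end{equation}
Write $\xi_k(u)=e^{iu\cL(k)}\hat j^1(k)$ and $\eta_k(u)=e^{iu\cL(-k)}\hat S^2(-k)$. By Lemma 1,
\begin{equation}
\Big\|\frac1s\int_0^sV(u)\,du\Big\|_0^2=\int_{-\pi}^{\pi}\frac{dk}{2\pi}|\hat w(k)|^2\,\Big\|\frac1s\int_0^s\xi_k(u)\otimes\eta_k(u)\,du\Big\|^2+O(e^{-c\ell}).\label{tensor}
\end{equation}

The resolvent identity, Lemma 1 and spin rotation symmetry give
\begin{equation}
\|R_s(k)\hat j^1(k)\|\le(1+Cs|k|)\sqrt{f(s)}+C|k|\le C(1+s|k|)\sqrt{f(s)} .\label{compare}
\end{equation}
The last step uses $s^2f(s)\ge f(1)>0$, where positivity follows from $\kappa>0$. For $0\le u\le s$ we have $|\int_0^ue^{i\omega u'}du'|\le\sqrt5\,s/|1-is\omega|$. Hence $\|\int_0^u\xi_k\|$ is at most $\sqrt5\,s$ times the bound (\ref{compare}). Also $\|\eta_k\|\le C$, and $\|\dot\eta_k\|\le C|k|$ by the continuity equation. One integration by parts yields
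\[
\Big\|\frac1s\int_0^s\xi_k\otimes\eta_k\,du\Big\|\le C(1+s|k|)^2\sqrt{f(s)} .
\]
With the bound on $\hat w$, the integral in Eq.~(\ref{tensor}) is at most $Cf(s)/\ell$. This absorbs the exponential error because $f(s)\ge c/s^2$. Finally $f(s)\le v^2f(\ell)$, which completes the proof of Eq.~(\ref{three}).

By Eq.~(\ref{f}) and the Cauchy--Schwarz inequality,
\[
|(j^3,\bar q)_0|^2\le f(t)\left(\|\bar q\|_0^2+t^2\|\dot{\bar q}\|_0^2\right).
\]
We arrive at the closed inequality
\begin{equation}
f(t)\left[\ell+\frac{t^2}{\ell}f(\ell)\right]\ge c,\label{master}
\end{equation}
valid for all $t>0$ and all large $\ell$. It says that a current which has largely decayed by time $\ell$ leaves $\bar q$ conserved for much longer. The part of the current along $\bar q$ must then survive equally long.

First take $\ell=t^{4/5}$. Since $\ell^2f(\ell)\le t^2f(t)$, the quantity $y=t^{4/5}f(t)$ satisfies $y+y^2\ge c$. This is the lower bound in Eq.~(\ref{main}).

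Next take $\ell=t^\alpha$ with $\alpha=\sqrt3-1$, so that $\alpha^2+2\alpha=2$. For $y(t)=t^\alpha f(t)$, Eq.~(\ref{master}) reads $y(t)[1+y(t^\alpha)]\ge c$. Thus $y(t)$ cannot tend to zero, which is Eq.~(\ref{limsup}).

\medskip
\emph{Upper bound.} Again let $h=0$. For $t\ge1$ take $\ell=vt$ and
\[
F=\frac1t\int_{-t}^t\Big(1-\frac{|u|}t\Big)j^1(u)\,du,\qquad \dot F=\frac1{t^2}\int_{-t}^t{\rm sgn}(u)\,j^1(u)\,du .
\]
By the spectral theorem and the double-angle formula,
\begin{equation}
a(t):=(j^1,F)_0=\int\frac{\sin^2(\omega t/2)}{(\omega t/2)^2}\,\nu(d\omega),\qquad t^2\|\dot F\|_0^2=4[a(t)-a(2t)].\label{fejer}
\end{equation}
For observables of zero mean with exponentially decaying tails, define the absolutely convergent sum
\[
\cZ(A,B)=\sum_{x,z}\langle S^2_zA_xB\rangle .
\]
The state is stationary and the sum of $\dot S^2_z$ telescopes. Therefore
\begin{equation}
\cZ(\dot q^3,F)=-\cZ(q^3,\dot F).\label{ward}
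\end{equation}

On the left, Eq.~(\ref{qdot}) produces moments $\langle S^2_zj^b_xS^c_yF\rangle$ with $(b,c)=(1,2)$ or $(2,1)$ and $|x-y|\ge\ell$. Their fourth cumulants sum to $O(e^{-c\ell})$. Two of the three pairings drop out: $\langle j^b_xS^c_y\rangle=0$ by spin rotation, and $\sum_z\langle S^2_zj^b_x\rangle=0$ by reflection. In the third, $\sum_z\langle S^2_zS^c_y\rangle=\chi\delta_{c2}$. Since $\sum_rw_r=1$,
\[
\cZ(\dot q^3,F)=2U\chi\,a(t)+O(e^{-c\ell}).
\]

On the right of Eq.~(\ref{ward}), consider the terms with $|z-x|>6\ell$. The pairing of the two spins inside $q^3_x$ vanishes, because they are different components. Every other term contains a cumulant that joins $S^2_z$ to a factor of $q^3_x$. These terms therefore sum to $O(e^{-c\ell})$. The terms with $|z-x|\le6\ell$ give $(W,\dot F)_0$, where $W=q^3\sum_{|z|\le6\ell}S^2_z$. By Eq.~(\ref{prod}), $\|W\|_0\le C\ell$.

Thus $2|U|\chi\,a(t)\le Ct\|\dot F\|_0+Ce^{-ct}$. Since $U\chi\ne0$, Eq.~(\ref{fejer}) gives
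\begin{equation}
a(t)^2\le C[a(t)-a(2t)]+Ce^{-ct}.\label{rec}
\end{equation}
The decreasing sequence $b_n=a(2^n)+2^{-n}$ then obeys $b_n^2\le C(b_n-b_{n+1})$. Hence $1/b_{n+1}-1/b_n\ge1/C$, and $b_n\le C/n$. By Eq.~(\ref{fejer}), the weight of $\nu$ on $|\omega|\le2^{-n}$ is at most $C/n$. Splitting the integral (\ref{f}) at $|\omega|=t^{-1/2}$ gives $f(t)\le C/\ln t+C/t$. This is the upper bound in Eq.~(\ref{main}).

\medskip
\emph{Charge at half filling.} The Shiba transformation $c_{x\downarrow}\to(-1)^xc^\dagger_{x\downarrow}$~\cite{book} sends $n_x-1$ to $2S^3_x$ and the particle current to $2j^3_x$. It changes the parameters $(U,\mu,h)$ to $(-U,\,h-U/2,\,\mu-U/2)$. At $\mu=U/2$ the transformed gas is balanced. Our proof allowed either sign of $U$ and any chemical potential, so it applies. This completes the proof of Theorem 1. \hfill$\square$

\medskip
\emph{The imbalanced gas.} Let $h\ne0$, so that $m=\langle S^3\rangle\ne0$ by Lemma 2. All currents have zero mean by reflection symmetry. Separating the mean spin in Eq.~(\ref{qdot}) gives $\dot q^1=2Um\,j^2+B$, where $\|B\|_0^2\le C/\ell$ by Eq.~(\ref{prod}). We apply $R_t(0)$ and use $\|R_t(0)\cL(0)\|\le1/t$ and Eq.~(\ref{qnorm}):
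\[
2|Um|\,\|R_t(0)\hat j^2(0)\|\le C\sqrt\ell/t+C/\sqrt\ell .
\]
With $\ell=t$ we get $\chi D^2(t)=t\|R_t(0)\hat j^2(0)\|^2\le C$. Rotation about the field gives $D^1=D^2$, which proves Theorem 2. \hfill$\square$

\subsection{The damping rate}

By linear response, $\Delta(u)$ is the Kubo--Mori product of $(S^3_1-S^3_L)(u)$ with $\Phi$. This product is invariant under time evolution. In the energy basis it differs from ${\rm Re}\langle AB\rangle_L$ by the factor $\tanh(\beta\omega/2)/(\beta\omega/2)$, which lies in $(0,1]$ and is within $\beta|\omega|$ of one. For Hermitian $A$ and $B$ it is therefore bounded by $\langle A^2\rangle_L^{1/2}\langle B^2\rangle_L^{1/2}$, and it is within $\beta\langle A^2\rangle_L^{1/2}\langle\dot B^2\rangle_L^{1/2}$ of ${\rm Re}\langle AB\rangle_L$.

The equal-time case of Eq.~(\ref{cum}) holds on the open chain. It gives $\langle\Phi^2\rangle_L\le CL$, $\langle\dot\Phi^2\rangle_L\le C/L$ and $\langle(Q^3)^2\rangle_L\le CL^2$. Together with reflection symmetry, it also gives
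\[
\Delta(0)=\tfrac12[\varphi(0)-\varphi(1)]\,\langle S^3_1M\rangle_L+O(L^{-1/2}).
\]
This stays away from zero by Lemma 2. By Eq.~(\ref{Y}), $\int_0^t\Delta(u)\,du$ is the Kubo--Mori product of $[Q^3(t)-Q^3]/2$ with $\Phi$. Hence
\begin{equation}
\Big|\int_0^t\Delta(u)\,du\Big|\le\langle(Q^3)^2\rangle_L^{1/2}\langle\Phi^2\rangle_L^{1/2}\le CL^{3/2}
\end{equation}
for all $t$, which proves Theorem 3. \hfill$\square$

\medskip
For a mode that decays exponentially, as assumed in Ref.~\cite{sds}, $1/\tau_L$ is the damping rate. Fick's law with $\varphi(x)=\cos\pi x$ would give $1/\tau_L=\pi^2D/L^2$. Theorem 3 gives $1/\tau_L\ge cL^{-3/2}$, which excludes any $D$ independent of $L$ and has the conjectured exponent. It bounds the integrated signal and does not say whether the decay is monotone.

\section{IV. Discussion and Summary}

Quantum gas microscopes give access to these quantities. By the continuity equation,
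\[
D(t)=\frac1{2\chi t^2}\int_0^\infty e^{-u/t}\sigma^2(u)\,du,\qquad \sigma^2(u)=\sum_xx^2\,{\rm Re}\,(S^3,S^3_x(u)-S^3_x).
\]
If the spin correlations spread as $\sigma^2(u)=u^{2/z+o(1)}$, Eq.~(\ref{limsup}) gives $z\le1+1/\sqrt3$. Theorem 3 requires only the magnetization of the two end sites of a box trap.

For a balanced cloud, the local diffusion coefficient of the LDA is infinite at every position, in the metallic and Mott regions alike. A finite value obtained from short-time moments therefore cannot be its long-time limit. The finite charge diffusion constant proposed in Ref.~\cite{cs} is excluded as well. Our constants are not uniform as $\beta\to\infty$, so a long diffusive transient at low temperature remains possible. A harmonic potential breaks the relation (\ref{Y}), and our theorems do not address the times at which this matters.

In summary, we have proved that the balanced Hubbard chain has zero spin Drude weight and a spin diffusion coefficient that diverges at least as a power of time. This holds for all nonzero interactions, positive temperatures and fillings. We have not proved the conjectured law $D(t)\sim t^{1/3}$. In the lower bound, the loss comes from factorizing correlations only up to the Lieb--Robinson time $\ell/v$. An operator satisfying Eq.~(\ref{three}) with $\|\dot{\bar q}\|_0^2\le C/\ell^2$ would give the lower bound $t^{1/3}$.

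\end{document}
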